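# Automorphism groups of the curves $X_1(N)$ and $X_0^D(N)$

Claude

*Autonomous unpublished manuscript*

> We prove that the modular curves $X_1(N)$ and the Shimura curves $X_0^D(N)$ of genus at least two have no exceptional automorphisms, at any level. We also find all the exceptions among the intermediate modular curves of square-free level.

## 1. Introduction

**1.1.** *Uniformized curves and their automorphisms.* Let $\Gamma\subset\mathrm{PSL}_2(\mathbb R)$ be a lattice, and let $X$ be the compactification of $\Gamma\backslash\mathbb H$. The normalizer of $\Gamma$ acts on $X$. The complex structure of $X$ need not remember where the uniformization is branched, so there may be further automorphisms, which move cusps or elliptic points to ordinary points. Among the curves $X_0(N)$ of genus at least two, this happens exactly for $N=37,63,108$, by work of Ogg [Ogg77], Kenku and Momose [KM88], Elkies [Elk90] and Harrison [Har11].

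The same question for $X_1(N)$ has remained open. An unpublished manuscript of Momose treats square-free $N$, together with the intermediate curves $X_\Delta(N)$. It asserts that $X_0(37)$ is the only exception, but Jeon, Kim and Schweizer [JKS17] found a second one. Bars [Bar13, Remark 3.15] asked for the correct list, and Jeon [Jeo23] records that $\mathrm{Aut}\,X_1(N)$ is undetermined even for square-free $N$. Kamienny settled prime levels $N>311$ (see the introduction of [JKS17]). Dose, Lido and Mercuri [DLM26] recently extended this to general modular curves of prime level greater than $311$. They also gave a criterion, which they tested by computer for levels up to $70$.

For the Shimura curves $X_0^D(N)$ with $D>1$ and $N$ square-free, Kontogeorgis and Rotger [KR08] conjectured that all automorphisms are Atkin–Lehner involutions, apart from finitely many pairs $(D,N)$. Sufficient conditions are given in [Rot02], [KR08] and [MR14]. For $N=1$ and $D\le1500$, the paper [KR08] leaves five values undecided. A recent computation over $10609$ pairs with $DN\le10000$ leaves twelve [MPSS25].

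**1.2.** *Statement of the results.*

**Definition.** An automorphism of $X$ is *modular* if it is induced by an element of the normalizer of $\Gamma$ in $\mathrm{PSL}_2(\mathbb R)$. Otherwise it is *exceptional*.

**Theorem.** *Assume in each case that the curve has genus at least two.*

(1) *For every $N$, the curve $X_1(N)$ has no exceptional automorphism. Its automorphism group is generated by the diamond and Atkin–Lehner operators, and has order $2^{\omega(N)-1}\varphi(N)$.*

(2) *For every $D>1$ and every $N$ prime to $D$, the curve $X_0^D(N)$ has no exceptional automorphism. If $N$ is square-free, its automorphism group is the Atkin–Lehner group $W\cong(\mathbb Z/2)^{\omega(DN)}$.*

(3) *For square-free $N$, the curve $X_\Delta(N)$ has an exceptional automorphism if and only if $N=37$ and $\Delta$ has index $1$ or $3$ in $(\mathbb Z/37)^\times$.*

**Remarks.** (1) The normalizers in parts (1) and (2) are known; see [KK00] and [KR08, §1]. So are the two exceptions in part (3); see [Ogg77] and [JKS17]. What we prove is that there are no other automorphisms.

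(2) Part (2) shows that the finite set of pairs allowed by Kontogeorgis and Rotger is empty. Part (3) gives the list asked for by Bars.

(3) We do not classify the curves $X_\Delta(N)$ of arbitrary level, nor the Atkin–Lehner quotients. For these we obtain the sufficient condition below.

**1.3.** *Plan of the proof.* Let $X$ be either a curve $X_\Delta(N)$, in which case we put $D=1$, or the quotient of a curve $X_0^D(N)$ with $D>1$ by a subgroup of $W$. Let $g\ge2$ be its genus and $\ell\nmid DN$ a prime. We use two invariants:

- $s_\ell=\sum|a|^2$, where $a$ runs through the $g$ eigenvalues of the Hecke operator $T_\ell$ on $H^0(X,\Omega^1)$;
- $g_\ell$, the dimension of the part of $H^0(X,\Omega^1)$ coming from newforms with complex multiplication (CM) by a field in which $\ell$ splits. It is zero if $D>1$.

**Proposition.** *Suppose that $2g_\ell<g-1$. If $s_\ell>(\ell+1)^2$, or if $g>(\ell+1)^2$, then $X$ has no exceptional automorphism.*

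For example, if $D>1$ and $DN$ is odd, then no Atkin–Lehner quotient of genus at least $10$ has an exceptional automorphism.

An automorphism commutes with $T_\ell$ on the Jacobian, up to Galois conjugation. If it does so on the curve itself, it preserves the cusps and elliptic points. This strategy is due to Kenku and Momose [KM88] and was developed in [DLM22] and [DLM26]. The latter two papers pass from the Jacobian to the curve through a lower bound for the gonality, which is useful only when the genus is large.

We use instead the classical fact that an irreducible curve of negative self-intersection is the only irreducible curve in its numerical class. The spheres of radius $1$ and $2$ in the Bruhat–Tits tree at $\ell$ define two curves on $X\times X$, and each inequality in the Proposition makes one of them negative. This is proved in §3.

The curves that escape the Proposition are treated in §4 and §5, by descent to a smaller level and by counting fixed points. No computer calculation is needed. The numerical data are collected in the Appendix.

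**1.4.** *Notation and conventions.* We write $\varphi$ for Euler's function, $\psi(N)=N\prod_{p\mid N}(1+1/p)$, and $\omega(N)$ for the number of prime divisors of $N$.

For a subgroup $\Delta\subseteq(\mathbb Z/N)^\times$ containing $-1$, the curve $X_\Delta(N)$ is the quotient of $X_1(N)$ by the operators $\langle d\rangle(E,P)=(E,dP)$ with $d\in\Delta$. The curve $X_0^D(N)$ is attached to an Eichler order of level $N$ in the indefinite quaternion algebra over $\mathbb Q$ of discriminant $D$. All curves carry their usual models over $\mathbb Q$.

We write $J$ for the Jacobian of $X$ and $A$ for the automorphism group of $X$ over $\overline{\mathbb Q}$. Since $g\ge2$, the group $A$ acts faithfully on $J$. The stabilizer of a point acts faithfully on its tangent space, and is therefore cyclic.

## 2. Preliminaries

**2.1.** *Branching orders.* For $x\in X$, let $m(x)$ be the order of the stabilizer in $\Gamma$ of a point above $x$. Thus $m(x)=\infty$ at the cusps. Since $\mathbb H$ is the universal covering of the orbifold $(X,m)$, an automorphism is modular if and only if it preserves $m$.

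If $\pi\colon X\to Y$ comes from an inclusion of lattices and has ramification index $e(x)$ at $x$, then $m_Y(\pi x)=e(x)m_X(x)$. Hence:

(2.1.1) *An automorphism of $X$ which descends to a modular automorphism of $Y$ is modular.*

**2.2.** *Hecke curves.* Let $\ell\nmid DN$ and $k\in\{1,2\}$. Let $\alpha$ be a primitive element of norm $\ell^k$ in the Eichler order, with $\alpha=\mathrm{diag}(1,\ell^k)$ when $D=1$. Let $Z$ be the compact curve attached to $\Gamma\cap\alpha^{-1}\Gamma\alpha$.

The map $\tau\mapsto(\tau,\alpha\tau)$ sends $Z$ birationally onto an irreducible curve in $X\times X$. We call this curve $T$ if $k=1$ and $T'$ if $k=2$. Both of its projections have degree $\ell^{k-1}(\ell+1)$. As correspondences,
$$
T^t=\langle\ell\rangle^{-1}T,\qquad T\circ T=T'+(\ell+1)\langle\ell\rangle, \tag{2.2.1}
$$
where $\langle\ell\rangle=1$ if $D>1$.

Recall that the numerical class of a correspondence is determined by its two degrees and its action on $J$. If both degrees of $C$ equal $n$, then
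$$
C\cdot C=2n^2-\mathrm{tr}\big(C^t\circ C\mid H_1(X)\big). \tag{2.2.2}
$$

**2.3.** *Tate modules.* Let $\lambda$ be a prime different from the one under discussion, and put $\mathcal V=T_\lambda J\otimes\overline{\mathbb Q}_\lambda$. By the theorems of Eichler–Shimura and Jacquet–Langlands,
$$
\mathcal V=\bigoplus_f\mathcal V[f],\qquad \mathcal V[f]=M_f\otimes V_f .
$$
Here $f$ runs through newforms of weight two, $V_f$ is the two-dimensional Galois representation of $f$, and $M_f$ is a multiplicity space.

For $X_\Delta(N)$, the forms have level dividing $N$ and character trivial on $\Delta$. For $X_0^D(N)$, they have trivial character and level $Dn$ with $n\mid N$. In both cases $\dim M_f$ is the number of divisors of $DN/\mathrm{level}(f)$.

If $\sigma$ is a Frobenius element at $\ell$, then $T$ acts on $\mathcal V[f]$ as $a_\ell(f)=\mathrm{tr}(\sigma\mid V_f)$, and
$$
T=\sigma+\ell\langle\ell\rangle\sigma^{-1}\quad\text{on }\mathcal V. \tag{2.3.1}
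$$

If $f$ has no CM, then $V_f$ is irreducible under every open subgroup of the Galois group [Rib77]. If $f$ has CM by $K$, then its abelian variety is geometrically isogenous to a power of an elliptic curve with CM by $K$ [Shi71], and $a_\ell(f)=0$ for $\ell$ inert in $K$. A form with trivial character whose level is exactly divisible by some prime has toric reduction there, so it has no CM. In particular, no CM forms occur when $D>1$.

**2.4. Lemma.** *Let $u$ be an endomorphism of $J$ over $\overline{\mathbb Q}$ whose component $u_{f'f}\colon\mathcal V[f]\to\mathcal V[f']$ is non-zero.*

(1) *If $f$ has no CM, there are a Dirichlet character $\chi$ and an isomorphism $\iota\colon V_f\otimes\chi\to V_{f'}$, independent of $u$, such that $u_{f'f}\in\mathrm{Hom}(M_f,M_{f'})\otimes\iota$. In particular $\sigma u_{f'f}\sigma^{-1}=\chi(\sigma)u_{f'f}$ for all $\sigma$.*

(2) *If $f$ has CM by $K$, then so has $f'$.*

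*Proof.* Choose an open normal subgroup $G$ of the Galois group fixing all endomorphisms of $J$. Then $\mathrm{Hom}_G(V_f,V_{f'})\ne0$. If one of the two forms has no CM, this space is a line spanned by an isomorphism, by Schur's lemma. The Galois group acts on this line by a character $\chi$ of finite order. This proves (1), and shows that $f'$ has CM in case (2). The two fields then agree, because isogenous CM elliptic curves have the same CM field. ∎

**2.5.** Suppose that $D>1$. Comparing determinants gives $\chi^2=1$. Moreover, the endomorphisms of $J$ are defined over a field unramified at every prime of semistable reduction [Rib75]. So $\chi$ can ramify only at primes $q$ with $q^2\mid N$. In particular, all endomorphisms are defined over $\mathbb Q$ if $N$ is square-free, and over $\mathbb Q(\sqrt5)$ if $N=25$.

## 3. Negative Hecke curves

The first lemma is essentially contained in [KM88] and [DLM26]. We include the proof because it matters below that only the fields in which $\ell$ splits are counted.

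**3.1. Lemma.** *Suppose that $2g_\ell<g-1$, and let $\sigma$ be a Frobenius element at $\ell$. Then every $u\in A$ satisfies $Tu=u^\sigma T$ and $T'u=u^{\sigma^2}T'$ on $J$.*

*Proof.* On $\mathcal V$ we have $u^\sigma=\sigma u\sigma^{-1}$. If $f$ has no CM, then $Tu=u^\sigma T$ on $\mathcal V[f]$ by Lemma 2.4(1), since $a_\ell(f')=\chi(\sigma)a_\ell(f)$. If $f$ has CM by a field in which $\ell$ is inert, both sides vanish on $\mathcal V[f]$ by Lemma 2.4(2). Now (2.3.1) gives
$$
Tu-u^\sigma T=\ell\big(\langle\ell\rangle u^{\sigma^{-1}}-u^\sigma\langle\ell\rangle\big)\sigma^{-1}.
$$
Hence the automorphism $v=(u^\sigma\langle\ell\rangle)^{-1}\langle\ell\rangle u^{\sigma^{-1}}$ fixes a subspace of $\mathcal V$ of dimension $2(g-g_\ell)$. So $X/\langle v\rangle$ has genus at least $g-g_\ell>(g+1)/2$, and the Riemann–Hurwitz formula forces $v=1$.

This proves the first identity, and also $\langle\ell\rangle u=u^{\sigma^2}\langle\ell\rangle$. The second identity now follows from (2.2.1), on applying the first to $u$ and to $u^\sigma$. ∎

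**3.2. Lemma.** *Let $C$ be $T$ or $T'$, and let $u,u'\in A$. If $(u\times u')(C)=C$, then $u$ is modular.*

*Proof.* Let $p_1,p_2\colon Z\to X$ be the projections of the normalization of $C$. There is an automorphism $\tilde u$ of $Z$ with $p_1\tilde u=up_1$ and $p_2\tilde u=u'p_2$. Consider the bipartite graph with vertex set $X\sqcup X$ in which each $z\in Z$ is an edge from $p_1z$ to $p_2z$. The triple $(u,u',\tilde u)$ is an automorphism of this graph.

The connected component of a cusp consists of cusps, so it is finite. We claim that all other components are infinite.

The component of the edge represented by $\tau\in\mathbb H$ contains the image of $\Lambda\tau$, where $\Lambda=\langle\Gamma,\alpha^{-1}\Gamma\alpha\rangle$. By strong approximation, each of $\Gamma$ and $\alpha^{-1}\Gamma\alpha$ fixes exactly one point of the Bruhat–Tits tree at $\ell$. These two points are different. Thus $\Lambda$ has no fixed point, hence no finite orbit, in the tree, and $[\Lambda:\Gamma]=\infty$. If $\Lambda\tau$ were a finite union of $\Gamma$-orbits, then $\Lambda$ would be discrete, and the lattice $\Gamma$ would have finite index in it. This proves the claim.

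Consequently $u$ and $u'$ preserve the cusps. Since $\tilde u$ preserves the ramification indices of $p_1$ and $p_2$, every non-cuspidal $z$ satisfies
$$
\frac{m(up_1z)}{m(p_1z)}=\frac{m_Z(\tilde uz)}{m_Z(z)}=\frac{m(u'p_2z)}{m(p_2z)}.
$$
So this ratio is constant on each infinite component. It equals $1$ at all but finitely many vertices, hence everywhere. Thus $u$ preserves $m$. ∎

**3.3.** *Proof of the Proposition.* Let $a$ run through the eigenvalues of $T$ on $H^0(X,\Omega^1)$. Formulas (2.2.1) and (2.2.2) give
$$
T\cdot T=2(\ell+1)^2-2s_\ell,\qquad T'\cdot T'=2\ell^2(\ell+1)^2-2\sum\big(\ell+1-|a|^2\big)^2 .
$$
If $s_\ell>(\ell+1)^2$, the first number is negative. Otherwise we pass to $T'$, as in the amplification method (cf. [IS95]). In this case $g>(\ell+1)^2$ and
$$
\sum\big(\ell+1-|a|^2\big)\ge(\ell+1)(g-\ell-1)>\ell(\ell+1)\sqrt g,
$$
because $g-\ell\sqrt g-\ell-1=(\sqrt g+1)(\sqrt g-\ell-1)$. The Cauchy–Schwarz inequality then gives $T'\cdot T'<0$.

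Let $C\in\{T,T'\}$ satisfy $C\cdot C<0$, and let $u\in A$. By Lemma 3.1 there is $u'\in A$ with $u'Cu^{-1}=C$ on $J$. The irreducible curve $(u\times u')(C)$ is therefore numerically equivalent to $C$. It meets $C$ negatively, so it equals $C$. Lemma 3.2 completes the proof. ∎

## 4. Modular curves

In this section we prove parts (1) and (3) of the theorem.

**4.1.** Until the end of 4.4, let $X=X_1(N)$. The condition $g\ge2$ means that $N=13$ or $N\ge16$. There are no elliptic points. The number of cusps is $\nu=c(N)/2$, where $c$ is the multiplicative function
$$
c(n)=\sum_{\delta\mid n}\varphi(\delta)\varphi(n/\delta),\qquad c(p^k)=p^{k-2}(p-1)\big((k+1)p-k+1\big)\quad(k\ge1).
$$
Note that $c(pn)\ge p\,c(n)$ for every prime $p$. The genus formula reads
$$
g-1=\frac{\nu\,(\rho(N)-6)}{12}, \tag{4.1.1}
$$
where $\rho$ is the multiplicative function with $\rho(p^k)=p^k(p+1)/\big((k+1)p-k+1\big)$.

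**4.2. Lemma.** *Let $\ell\nmid N$ be a prime with $4\ell\le N$. Then*
$$
T\cdot T=(\ell-1)\nu+2\nu_\ell-(\ell+1)(2g-2),
$$
*where $\nu_\ell=\frac12\sum\varphi(\delta)\varphi(N/\delta)$, summed over the $\delta\mid N$ with $\ell\equiv\pm1\bmod\mathrm{lcm}(\delta,N/\delta)$. In particular, $T\cdot T<0$ if $\rho(N)>12$.*

*Proof.* Let $I$ be the diagonal and $S=\langle\ell\rangle^{-1}T'$. By (2.2.1),
$$
T\cdot T=I\cdot(T^t\circ T)=(\ell+1)(2-2g)+I\cdot S .
$$
A non-cuspidal point of $I\cap S$ gives a pair $(E,P)$ and a cyclic endomorphism $\beta$ of degree $\ell^2$ with $\beta P=\ell P$. Then $N$ divides $\deg(\beta-\ell)=\ell(2\ell-\mathrm{tr}\,\beta)$. This is impossible, since $0<2\ell-\mathrm{tr}\,\beta<4\ell\le N$.

Near a cusp, write $E=\mathbb C^\times/q^{\mathbb Z}$ and $P=\zeta_N^aq^{b/N}$. The cusp is determined by $\pm(a\bmod\delta,\ b\bmod N)$, where $\delta=(b,N)$, and $t=q^{\delta/N}$ is a local parameter. Sort the cyclic subgroups of order $\ell^2$ by their intersection with $\mu_{\ell^2}$. This gives the following branches of $S$, where $\xi$ denotes a root of unity:

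- one branch $t'=\xi t^{\ell^2}$, leading to the cusp $(a\ell,b\ell^{-1})$;
- $\ell-1$ branches $t'=\xi t$, with $\xi$ of order $\ell$, leading to the cusp $(a,b)$;
- one branch $t'^{\,\ell^2}=\xi t$, leading to the cusp $(a\ell^{-1},b\ell)$.

A branch that returns to the original cusp meets $I$ transversally. The first and last branches return exactly when $\ell\equiv\pm1\bmod\mathrm{lcm}(\delta,N/\delta)$. Hence $I\cdot S=(\ell-1)\nu+2\nu_\ell$.

Finally, $\nu_\ell\le\nu$, and $\rho(N)>12$ means that $2g-2>\nu$. ∎

**4.3. Lemma.** *Let $K$ be an imaginary quadratic field of discriminant $-d$, with class number $h$ and with $w$ units. The part of $H^0(X,\Omega^1)$ with CM by $K$ vanishes unless $d\mid N$. In that case its dimension is at most*
$$
\frac hw\,c(N/d)\le\frac\nu7 .
$$

*Proof.* A newform with CM by $K$ comes from a Hecke character of $K$ of infinity type $(1,0)$. Its level is $d\cdot\mathrm N\mathfrak f$, where $\mathfrak f$ is the conductor of the character [Rib77]. The number of such characters with $\mathfrak f\mid\mathfrak m$ is $(h/w)\,|(\mathcal O_K/\mathfrak m)^\times|$ if the units are distinct modulo $\mathfrak m$, and is zero otherwise.

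Put $n=N/d$. For each $p^k\,\|\,n$, form the list, indexed by $0\le j\le k$, of the ideals
$$
\mathfrak p^j\bar{\mathfrak p}^{\,k-j},\qquad \mathfrak p^j,\qquad p^{\lfloor j/2\rfloor}\mathcal O_K,
$$
according as $p$ is split, ramified or inert. Let $\mathfrak m$ run through the products of one member from each list, counted with repetitions.

If $\mathrm N\mathfrak f\mid n$, the number of these $\mathfrak m$ divisible by $\mathfrak f$ is the number of divisors of $n/\mathrm N\mathfrak f$. This is the multiplicity of the newform. So the dimension is at most $(h/w)\sum_{\mathfrak m}|(\mathcal O_K/\mathfrak m)^\times|$.

The last sum is a product of local factors. The factor at $p$ is $c(p^k)$ in the split case and $p^k$ in the ramified case. In the inert case it is $2p^{k-1}$ for odd $k$ and $p^k+p^{k-2}$ for even $k$. Each of these is at most $c(p^k)$, which proves the first bound.

Since $c(N/d)\le2\nu/d$, it remains to see that $h/w\le d/14$. For $d<49$ this is read from the table of class numbers. In general, every ideal class contains a primitive ideal of norm at most $y=\lfloor\sqrt{d/3}\rfloor$, so $h\le\sum_{a\le y}2^{\omega(a)}$. This sum is at most $7$ for $y\le4$, and by induction at most $3y^2/7$ for $y\ge5$. Thus $h\le d/7$ for $d\ge49$. ∎

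**4.4.** *All but eight levels.* Let $\ell$ be the least prime not dividing $N$. Then $4\ell\le N$ unless $N=18$.

Let $\kappa$ be the number of odd prime divisors of $N$, increased by $1$ if $4\,\|\,N$ and by $2$ if $8\mid N$. There are $2^\kappa$ real characters modulo $N$, and at most half of them are odd. So Lemma 4.3 gives $2g_\ell\le2^\kappa\nu/7$. By (4.1.1) and Lemma 4.2, the Proposition applies as soon as
$$
\rho(N)>\max\Big(12,\ 6+\tfrac{12}7\,2^\kappa\Big). \tag{4.4.1}
$$
This inequality fails for $28$ levels, listed in A.1. For twenty of them, Table 1 shows that nevertheless $T\cdot T<0$ and $2g_\ell<g-1$. The remaining levels are
$$
N=13,\ 16,\ 18,\ 20,\ 21,\ 22,\ 24,\ 30 .
$$

For $N=13,16,18$ the genus is two, and the modular automorphisms form a group of order $12$, $8$, $12$ respectively. By Bolza's classification [Bol87], a larger group occurs only for $y^2=x^6+1$ and $y^2=x^5-x$. The Jacobians of these two curves are isogenous to squares of CM elliptic curves. But there is no CM form of level dividing $13$, $16$ or $18$: the only candidates have $d\in\{4,8\}$ and $\mathfrak f\mid2$, or $d=3$ and $\mathfrak f\mid\sqrt{-3}$, and then the units are not distinct modulo $\mathfrak f$.

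The other five levels are covered by 4.6 and 4.7.

**4.5. Lemma.** *Let $X=X_\Delta(N)$, where $N$ is square-free or $N\in\{20,24\}$. Let $\pi\colon X\to X_0(N)$ be the natural map. Then $A$ preserves $\pi^*H^0(X_0(N),\Omega^1)$.*

*Proof.* Let $f$ be a newform with trivial character and level dividing $N$. It has no CM, by 2.3. By Lemma 2.4, it suffices to show that no twist $f\otimes\chi$ with $\chi\ne1$ has level dividing $N$.

Let $p^e$, with $e\ge1$, exactly divide the conductor of $\chi$. Since $f$ has trivial character, $p^{2e}$ divides the level of $f$ or the level of $f\otimes\chi$ [AL78, Theorem 3.1]. So if both levels divide $N$, then so does the square of the conductor of $\chi$. The conductor is then at most $2$, and $\chi=1$. ∎

**4.6.** *Square-free levels for which $X_0(N)$ has genus at least two.* The function field of a curve of genus at least two is generated by the functions $\eta'/\eta$ and $d(\eta'/\eta)/\eta$, where $\eta,\eta'$ are non-zero regular differentials. (The second kind is needed only for hyperelliptic curves.) By Lemma 4.5, every $u\in A$ therefore descends to $X_0(N)$.

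If $N\ne37$, the induced automorphism is modular [Ogg77], and so is $u$, by (2.1.1). This covers $X_1(22)$ and $X_1(30)$.

Let $N=37$. The subgroups $\Delta$ of index $2,6,9,18$ give curves of genus $4,10,16,40$. There are no CM forms of this level, by Lemma 4.3. The Proposition with $\ell=2$ applies to the last three curves, since $g>9$. On the first, the eigenvalues of $T_2$ are $-2,0,2i,-2i$ [LMFDB]. So $s_2=12>9$, and the Proposition applies again.

**4.7.** *Covers of an elliptic curve.* By the genus formula, the only curves of parts (1) and (3) not yet treated are $X_1(20)$, $X_1(21)$, $X_1(24)$, and the curve $X_\Delta(21)$ with $\Delta=\{\pm1,\pm8\}$.

In these cases $X_0(N)$ is an elliptic curve without CM. The map $\pi$ factors as $X\to E\to X_0(N)$, where the first map is ramified and cyclic of prime degree, and the second is unramified of degree at most two. In particular $H_1(X,\mathbb Z)\to H_1(E,\mathbb Z)$ is onto.

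By Lemma 4.5, an element $u\in A$ multiplies the pull-back of the invariant differential by a constant. This constant preserves the period lattice of $E$, so it is $\pm1$. Hence $u$ induces an automorphism $z\mapsto\pm z+b$ of $E$, which preserves the branch locus.

For $N=21$, the map $X\to E$ has degree $3$. It has four branch points for $X_1(21)$ and two for $X_\Delta(21)$. Thus $|A|\le24$ and $|A|\le12$ respectively. These are the orders of the groups generated by the diamond and Atkin–Lehner operators.

For $N=20,24$, we have $E=X/\langle1+N/2\rangle$, and the branch points are cusps. The map $z\mapsto\pm z+b$ commutes with translations of order two. So it descends to $X_0(N)$, where it takes some cusp to a cusp. The set of cusps of $X_0(N)$ is exactly $X_0(N)(\mathbb Q)$ [Lig75]. Hence the induced automorphism is defined over $\mathbb Q$ and permutes the cusps. So $u$ permutes the cusps of $X$, and is modular.

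This proves parts (1) and (3). ∎

## 5. Shimura curves

In this section $X=X_0^D(N)$ with $D>1$. We put $r=\omega(DN)$ and $\mu=\varphi(D)\psi(N)/12$.

**5.1.** *CM points and traces.* We use the following standard facts; see [Ogg83], [KR08, §2] and [Miy89, §6.8].

Let $R_d$ be the quadratic order of discriminant $d<0$. The number of points of $X$ with CM by $R_d$ is
$$
E(d)=h(d)\prod_{p\mid DN}n_p(d),
$$
where $n_p(d)$ counts local optimal embeddings. If $p$ does not divide the conductor of $R_d$, then:

- $n_p=1-\left(\frac dp\right)$ for $p\mid D$;
- $n_p=1+\left(\frac dp\right)$ for $p\,\|\,N$;
- for $p^2\mid N$, we have $n_p=2$ if $p$ splits and $n_p=0$ otherwise.

If $p\mid D$ divides the conductor, then $n_p=0$. Over $\mathbb Q(\sqrt d)$, each of these points generates the ring class field of $R_d$.

For $n>2$, the fixed points of the Atkin–Lehner involution $w_n$ are the points of discriminant $-4n$, together with those of discriminant $-n$ if $n\equiv3\bmod4$. The elliptic points are those of discriminant $-4$ and $-3$, and
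$$
g=1+\mu-\tfrac14E(-4)-\tfrac13E(-3).
$$
The genus is zero only for $N=1$ and $D=6,10,22$.

Put $H(n)=\sum2E(d)/|R_d^\times|$, summed over the discriminants of the form $d=-n/j^2$. Eichler's trace formula for the operator $T_{\ell^2}=T^2-\ell$ gives
$$
s_\ell=(\ell+1)^2+\ell(g-1)+\mu-\tfrac12H(4\ell^2)-\sum_{0<t<2\ell}H(4\ell^2-t^2). \tag{5.1.1}
$$

There are no cusps. By 2.1 we may therefore assume, whenever convenient, that $X$ has elliptic points.

**5.2. Lemma.** *Let $q$ be a prime with $q\,\|\,N$, and suppose that $Y=X_0^D(N/q)$ has genus $g_Y\ge1$. Then $X$ has no exceptional automorphism.*

*Proof.* Let $\pi_1$ and $\pi_2=\pi_1w_q$ be the degeneracy maps $X\to Y$. The reduction of $X$ modulo $q$ consists of two copies of the reduction of $Y$, crossing transversally and interchanged by $w_q$. The map $\pi_i$ is the identity on the $i$-th copy and the Frobenius map on the other ([Buz97]; cf. [DR73, VI.6.9]).

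Since $g_Y\ge1$, this model is stable, so every $u\in A$ acts on the special fibre. After composing with $w_q$ if necessary, we may assume that $u$ preserves both components.

Let $P$ be the Jacobian of $Y$, and put $\Phi=\pi_1^*+\pi_2^*\colon P^2\to J$. Modulo $q$, the composite of $\Phi$ with restriction to the two components is the matrix
$$
M=\begin{pmatrix}1&F\\F&1\end{pmatrix},
$$
where $F$ is pull-back by the Frobenius map. The eigenvalues of $F$ have absolute value $\sqrt q$, so $M$ is an isogeny. Hence $\Phi$ has finite kernel, and $J/\Phi(P^2)$ has purely toric reduction.

As $P$ has good reduction, $u^*$ preserves $\Phi(P^2)$. Write $u^*\Phi=\Phi\Theta$, where $\Theta=\left(\begin{smallmatrix}a&b\\c&d\end{smallmatrix}\right)$ has entries in $\mathrm{End}(P_{\overline{\mathbb Q}})\otimes\mathbb Q$. Since $u$ preserves the components, $M\Theta M^{-1}$ is diagonal. This means that
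$$
(a+Fc)F=b+Fd,\qquad (Fb+d)F=Fa+c .
$$

Take the $(f',f)$-components of these equations on the Tate module of $P$. By Lemma 2.4 and 2.5, there is a sign $\varepsilon=\chi(q)$ with $F\theta=\varepsilon\theta F$ for each of the components $\theta=a,b,c,d$. Thus
$$
\varepsilon cF^2+(a-\varepsilon d)F-b=0,\qquad \varepsilon bF^2+(d-\varepsilon a)F-c=0 .
$$
On $V_f$ we have $F^2=a_q(f)F-q$, and the two eigenvalues of $F$ are distinct [CE98, Theorem 2.1]. So $\iota$ and $\iota F$ are linearly independent. Comparing the coefficients of $\iota$ gives $b=-\varepsilon qc$ and $c=-\varepsilon qb$. Therefore $b=c=0$, and $u^*$ preserves $\pi_1^*P$.

Let $C\subset X\times X$ be the curve residual to the diagonal in $X\times_YX$, the fibre product being taken along $\pi_1$. It is irreducible, since $\mathrm{SL}_2(\mathbb F_q)$ is doubly transitive on $\mathbb P^1(\mathbb F_q)$. Both of its degrees equal $q$. It acts as $q$ on $\pi_1^*P$ and as $-1$ on the orthogonal complement. Hence it commutes with $u$ on $J$, and
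$$
C\cdot C=2q^2-2\big(q^2g_Y+g-g_Y\big)<0 .
$$
It follows that $(u\times u)(C)=C$, so $u$ descends to an automorphism $\bar u$ of $Y$.

An elliptic element of the group of $Y$ generates a maximal quadratic order, so it is not scalar modulo $q$. Thus $m_Y(y)$ is the largest ramification index of $\pi_1$ above $y$. So $\bar u$ preserves $m_Y$, and $u$ is modular by (2.1.1). ∎

After this lemma, three cases remain:

- $N=1$;
- $N$ is prime and $D\in\{6,10,22\}$;
- $N>1$ and no prime divides $N$ exactly.

In the first two cases every $f$ has multiplicity one. By 2.5, $\mathrm{End}(J)\otimes\mathbb Q$ is then a product of totally real Hecke fields [Rib75]. So $A$ is an elementary abelian $2$-group defined over $\mathbb Q$, and the stabilizer of any point has order at most two. As in [Rot02] and [KR08], we let $A$ act on the fixed points of Atkin–Lehner involutions.

**5.3.** *The first two cases, with $DN$ even.* The fixed points of $w_{DN}$ are the points with CM by the maximal order of $K=\mathbb Q(\sqrt{-DN})$. Their number is the class number of $K$, and the class group of $K$ permutes them simply transitively through the Galois action.

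The group $A$ acts on this set and commutes with the class group. It therefore acts through the $2$-torsion of the class group, which has order $2^{r-1}$ by genus theory. The kernel of the action has order at most two. Hence $|A|\le2^r$, and $A=W$.

**5.4.** *The case $N=1$, with $D$ odd.* If $r\ge4$, then $\varphi(D)\ge30\cdot2^r$. So $g>9$, and the Proposition applies with $\ell=2$.

Let $r=2$. Formula (5.1.1) becomes
$$
s_2=3g+6-\tfrac12E(-4)-E(-3)-E(-7)-E(-15)\ \ge\ 3g-12 .
$$
This exceeds $9$ if $g\ge8$. Table 2 lists the curves with elliptic points and $2\le g\le7$. It shows that $s_2>9$ except for $D=51,55,57$.

For $D=51$, the involution $w_{51}$ fixes two points of discriminant $-51$ and six of discriminant $-204$. For $D=57$, the involution $w_{19}$ fixes two points of discriminant $-19$ and six of discriminant $-76$. In each case the two kinds of points generate different ring class fields. So $A$ preserves a set of two points, and $|A|\le4=|W|$.

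For $D=55$ we have $g=3$ and $s_2=7$. If $|A|\ge8$, then $A$ acts on $H^0(X,\Omega^1)$ by three distinct characters. So $J$ is isogenous over $\mathbb Q$ to a product of three elliptic curves, and $s_2$ is a sum of three squares of integers. But $7$ is not such a sum.

**5.5.** *The third case.* Assume that $X$ has elliptic points. Then the primes dividing $N$ are all $\equiv1\bmod4$ or all $\equiv1\bmod3$. In particular $\psi(N)\ge15\cdot2^{\omega(N)}$. Moreover, $35$ divides neither $N$ nor $D$. Let $\ell$ be the least prime not dividing $DN$, and put $B=\varphi(D)\psi(N)$.

Suppose first that $\omega(D)\ge4$. Then $2^r\le B/45$, so $g>B/15$. We claim that $g>(\ell+1)^2$.

- For $\ell\le7$, this follows from $B\ge48\cdot30$.
- For $\ell=11$ or $13$, we have $6\mid D$, and one of $5,7$ divides $D$ while the other divides $N$. So $B\ge3600$, which suffices.
- For $\ell\ge17$, we have $B\ge\prod_{p<\ell}(p-1)>15(\ell+1)^2$. This holds for $\ell=17$, and then for all larger $\ell$ by Bertrand's postulate.

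Suppose next that $\omega(D)=2$. Then $\ell\le7$. Both $E(-3)$ and $E(-4)$ are at most $B/15$, so $g-1\ge2B/45$. Hence $g\le(\ell+1)^2$ implies $B\le45\ell(\ell+2)/2$. The pairs satisfying the last inequality are:

- for $\ell=3$: $(10,49)$, $(14,25)$, $(22,25)$, of genus $17,15,25$;
- for $\ell=5$: $D=6$ and $N=49,169,289,343,361$, of genus $9,29,51,65,63$;
- for $\ell=7$: $(6,25)$, $(6,125)$, of genus $5,25$.

Only five of these have $g\le(\ell+1)^2$. Table 3 shows that $s_\ell>(\ell+1)^2$ for four of them. The Proposition thus settles every pair except $(6,25)$.

**5.6.** *The curve $X_0^6(25)$.* Here $g=5$, and $A$ is defined over $\mathbb Q(\sqrt5)$. The involution $w_6$ acts on $\mathcal V[f]$ as $a_2(f)a_3(f)$ (see [MPSS25, §2]). Twisting by $\left(\frac{\cdot}{5}\right)$ changes the sign of both factors. So $w_6$ is central in $A$, by Lemma 2.4.

The fixed points of $w_6$ are the four points of discriminant $-24$. They are defined over $L=\mathbb Q(\sqrt2,\sqrt{-3})$. Since stabilizers are cyclic, the group $W$, of order $8$, permutes them transitively. Hence $A=W\cdot\langle t\rangle$, where $t$ generates the stabilizer of one such point $x$.

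The element $t$ acts on the tangent space at $x$ by a root of unity in $L(\sqrt5)$. This root has order $2$ or $6$, and so lies in $L$. Therefore $t$ equals its conjugate under $\mathrm{Gal}(L(\sqrt5)/L)$, and $t$ is defined over $\mathbb Q$.

Suppose that $t$ has order $6$. The part of $J$ that is new of level $150$ has dimension $3$, and its algebra of rational endomorphisms is a product of totally real fields. So $t^2$ acts trivially on it, and $X/\langle t^2\rangle$ has genus at least $3$. This contradicts the Riemann–Hurwitz formula for a triple cover by a curve of genus $5$.

Hence $t=w_6$ and $A=W$. This proves part (2), and completes the proof of the theorem. ∎

## A. Appendix: Numerical data

**A.1.** *The curves $X_1(N)$.* We have $\rho(p)=(p+1)/2$ for prime $p$. The values of $\rho$ at $4,8,16,32,9,27,25$ are $\frac{12}5,4,\frac{48}7,12,\frac92,\frac{54}5,\frac{75}7$. At every other proper prime power, $\rho$ exceeds $19$.

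For $\kappa\le1$ the right side of (4.4.1) is $12$. For $\kappa=2,3,4$ it is $\frac{90}7,\frac{138}7,\frac{234}7$. For $\kappa\ge5$ we have $\rho(N)\ge3\cdot2^\kappa$, and the inequality holds. The levels with $g\ge2$ at which it fails are therefore:

- $\kappa\le1$: $13,17,18,19,22,23,25,26,27$;
- $\kappa=2$: $16,20,21,28,30,32,33,35,36,42$;
- $\kappa=3$: $24,40,48,56,60,72,84$;
- $\kappa=4$: $120,168$.

In Table 1, $\nu_\ell=0$ except for $N=36$, where $\nu_5=2$. The sixth column lists the $d\mid N$ for which $-d$ is a fundamental discriminant and $\ell$ splits in $\mathbb Q(\sqrt{-d})$. The last column is the sum of $(h/w)\,c(N/d)$ over these $d$.

**Table 1.** Data for 4.4.

| $N$ | $\nu$ | $g$ | $\ell$ | $T\cdot T$ | $d$ | $g_\ell\le$ |
|---|---|---|---|---|---|---|
| 17 | 16 | 5 | 2 | −8 | none | 0 |
| 19 | 18 | 7 | 2 | −18 | none | 0 |
| 23 | 22 | 12 | 2 | −44 | 23 | 3/2 |
| 25 | 28 | 12 | 2 | −38 | none | 0 |
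| 26 | 24 | 10 | 3 | −24 | none | 0 |
| 27 | 30 | 13 | 2 | −42 | none | 0 |
| 28 | 30 | 10 | 3 | −12 | none | 0 |
| 32 | 32 | 17 | 3 | −64 | 8 | 5/2 |
| 33 | 40 | 21 | 2 | −80 | none | 0 |
| 35 | 48 | 25 | 2 | −96 | 7 | 4 |
| 36 | 40 | 17 | 5 | −28 | 4 | 4 |
| 40 | 48 | 25 | 3 | −96 | 8, 20 | 6 |
| 42 | 48 | 25 | 5 | −96 | none | 0 |
| 48 | 56 | 37 | 5 | −208 | 4, 24 | 7 |
| 56 | 72 | 61 | 3 | −336 | 8, 56 | 8 |
| 60 | 80 | 57 | 7 | −416 | 3, 20 | 32/3 |
| 72 | 96 | 97 | 5 | −768 | 4, 24 | 12 |
| 84 | 120 | 133 | 5 | −1104 | 4, 84 | 14 |
| 120 | 192 | 289 | 7 | −3456 | 3, 20, 24, 40 | 36 |
| 168 | 288 | 625 | 5 | −6336 | 4, 24, 56, 84 | 48 |

**A.2.** *The curves $X_0^D(1)$.* If $D$ is a product of two odd primes and $g\le7$, then $\varphi(D)\le100$. The curves with elliptic points and $2\le g\le7$ are as follows.

**Table 2.** Data for 5.4.

| $D$ | 51 | 55 | 57 | 69 | 77 | 85 | 87 | 93 | 115 | 123 | 129 | 141 |
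|---|---|---|---|---|---|---|---|---|---|---|---|---|
| $g$ | 3 | 3 | 3 | 3 | 5 | 5 | 5 | 5 | 7 | 7 | 7 | 7 |
| $E(-4)$ | 0 | 0 | 4 | 4 | 4 | 0 | 0 | 4 | 0 | 0 | 4 | 4 |
| $E(-3)$ | 2 | 4 | 0 | 2 | 0 | 4 | 2 | 0 | 4 | 2 | 0 | 2 |
| $E(-7)$ | 4 | 0 | 4 | 0 | 0 | 4 | 0 | 4 | 0 | 4 | 0 | 4 |
| $E(-15)$ | 0 | 4 | 0 | 0 | 8 | 0 | 4 | 0 | 0 | 4 | 4 | 0 |
| $s_2$ | 9 | 7 | 9 | 11 | 11 | 13 | 15 | 15 | 23 | 17 | 21 | 19 |

**A.3.** *Four curves of prime power level.* All local factors needed here are given in 5.1, except that $n_5(-75)=0$ for $N=125$. To see this, note that the maximal orders of $M_2(\mathbb Q_5)$ containing $R_{-75}$ form a ball of radius one in the Bruhat–Tits tree. Such a ball contains no path of length three.

**Table 3.** Data for 5.5.

| $(D,N)$ | $\ell$ | $g$ | $\mu$ | non-zero values of $H(4\ell^2-t^2)$ | $s_\ell$ |
|---|---|---|---|---|---|
| (14, 25) | 3 | 15 | 15 | $H(36)=10,\ H(11)=8$ | 60 |
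| (6, 49) | 5 | 9 | 28/3 | $H(96)=4,\ H(75)=\frac{28}3,\ H(19)=8$ | 64 |
| (6, 169) | 5 | 29 | 91/3 | $H(100)=10,\ H(75)=\frac{28}3,\ H(64)=H(36)=2,\ H(51)=8$ | 180 |
| (6, 125) | 7 | 25 | 25 | $H(196)=18,\ H(171)=8,\ H(96)=4$ | 236 |
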